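# A characterization of Anosov-Katok systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Foreman and Weiss identified a restricted class of untwisted Anosov-Katok diffeomorphisms with the strongly uniform circular systems. We remove the restrictions. For every irrational rotation number, the ergodic Anosov-Katok diffeomorphisms of the disc or annulus, with arbitrary conjugacies and an approximating path of finite length, are up to isomorphism the tame twisted circular systems. The same class consists of the area preserving maps with subpolynomial derivative growth, and it has an intrinsic description. This corrects a conjecture of Foreman and Weiss and gives a spectral criterion for smooth realization.

## 1 Introduction

The search for smooth models of measure preserving transformations began with von Neumann [vN]. An ergodic zero entropy system with no smooth model has recently been announced [O], which makes it natural to ask for the exact reach of each known construction. In zero entropy the principal one is the method of conjugacy of Anosov and Katok [AK].

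> Which ergodic transformations does the Anosov-Katok method produce?

Foreman and Weiss [FW] answered this for one version of the method. Their conjugacies are untwisted and approximate exactly equidistributed permutations of rectangles. Their rationals satisfy $\alpha_{n+1}=\alpha_n+1/(k_nl_nq_n^2)$, with $l_n$ above an unspecified inductive bound. The resulting diffeomorphisms are, up to isomorphism, the strongly uniform circular systems with such coefficients. They proposed extending the representation to the twisted case.

Banerjee and Kunde [BK] made the theorem real-analytic on the torus. Kunde [Ku] found a symbolic representation for one particular twisted scheme, designed to give weak mixing. Every Liouville rotation number was reached for weakly mixing examples in [FS], and for realizations of rotations in [FSW]. Banerjee, Kunde and Wei [BKW] proved a necessary condition, the vanishing of slow entropy at polynomial scale.

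Here the conjugacies and the rationals are arbitrary. Let $M$ be the closed disc or annulus, and let $R_t$ be its rotation by $t$. Take rationals $\beta_n$ and area preserving $C^\infty$-diffeomorphisms $H_n$, isotopic to the identity, such that $h_{n+1}=H_n^{-1}H_{n+1}$ commutes with $R_{\beta_n}$. Let $\xi_n$ be the vector field generating $\phi_n^t=H_nR_tH_n^{-1}$, and put $T_n=\phi_n^{\beta_n}$.

One passes from $T_n$ to $T_{n+1}$ by following $\xi_{n+1}$ for time $\beta_{n+1}-\beta_n$. We assume only that this path has finite length:

$$\sum_n|\beta_{n+1}-\beta_n|\,\|\xi_{n+1}\|_{C^r}<\infty\quad\text{for every }r.\tag{1}$$

This holds whenever each $\beta_{n+1}$ is chosen close enough to $\beta_n$. The $T_n$ then converge in $C^\infty$. We call the limit an *Anosov-Katok diffeomorphism* with rotation number $\lim\beta_n$. The remaining terms in the theorems are defined in Sections 2 and 3.

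**Theorem 1 (Main result).** *Let $\alpha$ be irrational, let $M$ be the disc or the annulus, and let $T$ be an ergodic transformation of a non-atomic standard probability space. The following are equivalent:*

1. *$T$ is isomorphic to an Anosov-Katok diffeomorphism of $M$ with rotation number $\alpha$.*
2. *$T$ is isomorphic to a tame twisted circular system with rotation number $\alpha$.*
3. *$T$ is isomorphic to an area preserving $C^\infty$-diffeomorphism $f$ of $M$, isotopic to the identity, with rotation number $\alpha$ and $\|Df^m\|=|m|^{o(1)}$.*
4. *$T$ is regular and faithful for some Liouville sequence for $\alpha$.*

*In 3 one may replace $M$ by the torus. One may also replace diffeomorphisms by bi-Lipschitz homeomorphisms with $\operatorname{Lip}(f^m)=|m|^{o(1)}$.*

Condition 3 mentions no construction, and condition 4 mentions no model. Regularity is a quantitative form of rigidity together with a bound on the number of names.

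Foreman and Weiss conjectured that every ergodic zero entropy transformation with an irrational rotation factor is isomorphic to a uniform circular system. This fails for a simple reason. Their $(n+1)$-words are $q_n$-periodic outside a proportion $O(1/l_n)$, so their systems are rigid, whereas the product of a rotation with a zero entropy mixing system is not. For tame systems the correct statement replaces zero entropy by regularity.

**Theorem 2.** *An ergodic $T$ is isomorphic to an untwisted tame circular system with rotation number $\alpha$ if and only if it has the rotation by $\alpha$ as a factor and is regular for some Liouville sequence for $\alpha$. Such a $T$ is isomorphic to an untwisted Anosov-Katok diffeomorphism.*

Regularity can follow from the spectrum alone. Given a Liouville sequence $p_n/q_n$ and positive integers $b_n$, put

$$\mathcal G(b)=\Big\{m\alpha+\sum_nc_n(q_n\alpha-p_n)\bmod 1:\ m,c_n\in\mathbb Z,\ |c_n|\le b_n\text{ for all large }n\Big\}.$$

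**Theorem 3.** *Suppose that*

$$(\log q_n)\prod_{j\le n}(2b_j+1)=o\big(\log(1/|\alpha-p_n/q_n|)\big).$$

*Then every $T$ whose maximal spectral type is carried by $\mathcal G(b)$ is regular. If $T$ is also ergodic and faithful, it is isomorphic to an Anosov-Katok diffeomorphism of the disc.*

**What is not covered?** Theorem 1 does not describe all $C^\infty$-limits of conjugates of rotations, and it cannot be extended to them. Wang, Yu and Zhou [WYZ] have constructed such limits that are mixing, while the systems in Theorem 1 are rigid.

## 2 Preliminaries

We write $\mathbb T=\mathbb R/\mathbb Z$, $Z_q=\frac1q\mathbb Z/\mathbb Z$ and $e(t)=e^{2\pi it}$. The distance from $t$ to $\mathbb Z$ is $\|t\|$. Constants $C,c>0$ may change from line to line. We discard finitely many terms of a sequence when convenient.

### 2.1 Liouville sequences

A *Liouville sequence* for $\alpha$ consists of reduced fractions $\alpha_n=p_n/q_n$, with $q_n$ strictly increasing, such that

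$$\delta_n=|\alpha-\alpha_n|\quad\text{satisfies}\quad\log q_n=o(\log1/\delta_n).$$

A sequence of numbers is *tame* if it is at most $\delta_n^{-o(1)}$, and *negligible* if it is at most $\delta_n^{1-o(1)}$.

Since $|\alpha_{n+1}-\alpha_n|\ge1/(q_nq_{n+1})$, the $\delta_n$ eventually decrease, and $1/q_{n+1}$ is negligible. In particular $\log(1/\delta_{n+1})/\log(1/\delta_n)\to\infty$, and a tame sequence is at most $q_{n+1}^{o(1)}$. The product of a tame sequence and a negligible sequence is negligible. So are the tails of a negligible series.

**Definition 4.** A function $f\in L^1(X,\mu)$ is *regular* if for every $\kappa>0$ there is a tame sequence $K_n$ such that, for all large $n$:

**(R)** $\|f\circ T^m-f\|_1\le q_n^{-\kappa}$ whenever $|m|\le q_{n+1}$ and $\|m\alpha\|\le1/K_n$.

**(C)** There is a set $\mathcal V\subset\mathbb C^{q_{n+1}}$ with at most $K_n$ elements such that

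$$\int\min_{v\in\mathcal V}\frac1{q_{n+1}}\sum_{0\le j<q_{n+1}}|f(T^jx)-v_j|\,d\mu\le q_n^{-\kappa}.$$

The transformation $T$ is *regular* if the regular functions generate the $\sigma$-algebra. It is *faithful* if there is no prime $p$, dividing all large $q_n$, for which $T^{q_n/p}$ tends weakly to the identity.

Condition (C) is a covering number of the kind used in slow entropy [KT]. If $e(\alpha)$ is an eigenvalue then $T$ is faithful, since $\|(q_n/p)\alpha\|\ge1/p-o(1)$.

### 2.2 Diffeomorphisms

The annulus is $\mathbb A=\mathbb T\times[0,1]$. On the disc we use the coordinates $z=\sqrt y\,e(x)$. In both cases normalized area is $dx\,dy$ and $R_t(x,y)=(x+t,y)$. A construction is *untwisted* if $h_{n+1}$ preserves each sector $[i/q,(i+1)/q]\times[0,1]$, where $q$ is the denominator of $\beta_n$.

Consider an area preserving homeomorphism $f$ isotopic to the identity. On the disc, its rotation number is that of its restriction to the boundary. On the annulus, it is the mean horizontal displacement of a lift, mod 1. On the torus, rotation number $\alpha$ means that the mean displacement is $(\alpha,0)$ mod $\mathbb Z^2$. In each case

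$$\Delta(m):=\sup_zd(f^mz,z)\ge c\|m\alpha\|.\tag{2}$$

The method of conjugacy makes sense on any compact connected manifold with an effective smooth volume preserving circle action $R_t$. The customary convergence criterion there is

$$\sum_n|\beta_{n+1}-\beta_n|\,\|H_{n+1}^{\pm1}\|_{C^r}^{\,r}<\infty\quad\text{for every }r,\tag{3}$$

which implies (1).

## 3 Twisted Circular Symbolic Systems

Fix a Liouville sequence and a tame sequence of positive integers $k_n$. The letters of a word of length $q_n$ are indexed mod $q_n$. Write $p,q,k$ for $p_n,q_n,k_n$.

Given words $w_0,\dots,w_{k-1}$ of length $q$, define a word $\mathcal C_n(w_0,\dots,w_{k-1})$ of length $q_{n+1}$. Its $j$th letter is $w_\ell(p^{-1}i\bmod q)$ when

$$j\alpha_{n+1}\in\Big[\frac iq+\frac\ell{kq},\ \frac iq+\frac{\ell+1}{kq}\Big)\bmod1,\qquad0\le i<q,\quad0\le\ell<k.$$

Position $j$ is in the *boundary* if $j\alpha_{n+1}$ is within $\eta_n=q_n|\alpha_{n+1}-\alpha_n|$ of $Z_{kq}$. The boundary is a negligible proportion of the word.

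**Definition 5.** A *tame twisted circular system* with rotation number $\alpha$ is given by sets $\mathcal W_n$ of words of length $q_n$ in a finite alphabet, and probability vectors $\nu_n$ on $\mathcal W_n$, such that:

1. The $q_n|\mathcal W_n|$ cyclic shifts of the words in $\mathcal W_n$ are distinct.
2. Each $w\in\mathcal W_{n+1}$ agrees off the boundary with a specified word $\mathcal C_n(w_0,\dots,w_{k_n-1})$, where each $w_\ell$ is a cyclic shift of a word in $\mathcal W_n$.
3. $\nu_n(u)$ is the $\nu_{n+1}$-average of the proportion of the $w_\ell$ that are shifts of $u$.
4. $|\mathcal W_{n+1}|$ is tame.

The system is the shift with the weak limit of the $\nu_n$-averages of the periodic measures of the $n$-words. This limit exists by Lemma 10. The system is *untwisted* if every $w_\ell$ belongs to $\mathcal W_n$.

**Remark 6.** Suppose that $q_{n+1}=klq^2$ and $\alpha_{n+1}=\alpha_n+1/q_{n+1}$. At position $iklq+\ell lq+r$, with $0\le r<lq$, our word has the letter $w_\ell(r+j_i)$, where $j_i=p^{-1}i\bmod q$. Off the boundary it therefore agrees with the word

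$$\prod_{i<q}\prod_{\ell<k}b^{q-j_i}w_\ell^{\,l-1}e^{j_i}$$

of [FW]. Unique readability implies item 1. So their uniform circular systems satisfy Definition 5 as soon as

$$\log(k_nq_n|\mathcal W_{n+1}|)=o(\log l_n).$$

By Theorem 2, this explicit condition suffices for smooth realization.

## 4 Periodic Processes

It is convenient to separate the towers from the words that label them. We also allow towers whose height is a proper divisor of $q_n$.

**Definition 7.** A *circular process* consists of finite sets $S_n$ of labels, subgroups $\Gamma_s\subset Z_{q_n}$ for $s\in S_n$, and maps

$$\pi_n:S_{n+1}\times\mathbb T\to A_n:=\bigsqcup_{s\in S_n}\{s\}\times Z_{q_n}/\Gamma_s.$$

Each $\pi_n(s,\cdot)$ is a right-continuous, $\Gamma_s$-periodic step function with at most $K_n$ jumps, and

$$\pi_n(s,t+c)=\pi_n(s,t)+c\qquad(c\in Z_{q_n}).$$

We require $K_n$ and $|S_{n+1}|$ to be tame. The process is *free* if all $\Gamma_s$ are trivial. A free process is *untwisted* if the second coordinate of $\pi_n(s,t)$ is $\lfloor q_nt\rfloor/q_n$.

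Let $\Pi_n(s,s')$ be the length of the set of $t$ for which $\pi_n(s,t)$ has label $s'$. *Weights* are probability vectors $\nu_n$ on $S_n$ with $\nu_n=\nu_{n+1}\Pi_n$.

Each $\pi_n$ restricts to a map $A_{n+1}\to A_n$. Let $\Omega$ be the inverse limit. Let $\lambda_n$ be the $Z_{q_n}$-invariant probability on $A_n$ whose labels have distribution $\nu_n$.

**Lemma 8.** *There is a unique probability $\lambda$ on $\Omega$ whose marginals approach the $\lambda_n$ in total variation. For almost every $a\in\Omega$ there is a unique $Ua$ with $(Ua)_n=a_n+\alpha_n$ for all large $n$. The map $U$ is invertible and preserves $\lambda$. The distance of the $n$th marginal from $\lambda_n$, and the measure of $\{(Ua)_n\ne a_n+\alpha_n\}$, are negligible.*

⊢ The map $\pi_n$ sends $\nu_{n+1}\times\mathrm{Leb}$ to $\lambda_n$. Hence it sends $\lambda_{n+1}$ to within $CK_n/q_{n+1}$ of $\lambda_n$. These errors are negligible, so the images of $\lambda_N$ on $A_n$ converge as $N\to\infty$. The limits are the marginals of $\lambda$.

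Outside a set of negligible measure, $a_{n+1}+\alpha_n$ is farther than $2\delta_n$ from every jump. There

$$\pi_n(a_{n+1}+\alpha_{n+1})=\pi_n(a_{n+1})+\alpha_n.$$

The Borel-Cantelli lemma now defines $U$, and the same argument defines its inverse. The laws of $(Ua)_N$ and $a_N$ approach each other. Projecting to a fixed level shows that $\lambda$ is invariant. ⊣

We call $(\Omega,\lambda,U)$ the *limit* of the process. The next lemma plays the role of the isomorphism criterion in [FW].

**Lemma 9.** *Suppose that measurable maps $a_n:X\to A_n$ satisfy:*

1. *$\sum_n\mu\{a_n\ne\pi_n\circ a_{n+1}\}<\infty$.*
2. *$\sum_nq_n\,\mu\{a_n\circ T\ne a_n+\alpha_n\}<\infty$.*
3. *On a set of full measure, $x$ is determined by any tail of $(a_n(x))$.*

*Then $T$ is isomorphic to the limit of the process with suitable weights. If the label distributions of the $a_n$ are already weights, these can be used.*

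⊢ Let $\nu_n'$ be the label distribution of $a_n$. By 2, the law of $a_n$ is at a summable distance from the invariant measure with label distribution $\nu'_n$. With 1, this makes $\|\nu'_{n+1}\Pi_n-\nu'_n\|$ summable. Thus

$$\nu_n=\lim_N\nu_N'\Pi_{N-1}\cdots\Pi_n$$

defines weights, and $\|\nu_n-\nu_n'\|\to0$.

By 1, the point $\hat a_n=\lim_N\pi_n\cdots\pi_{N-1}a_N$ exists almost everywhere and equals $a_n$ for large $n$. The map $\hat a:X\to\Omega$ has law $\lambda$. It intertwines $T$ and $U$ by 2, and it is one-to-one by 3. ⊣

As a first application, take a free process and put $k_n=q_nK_n\lceil\log(1/\delta_n)\rceil^2$. Replacing $\pi_n(s,t)$ by $\pi_n(s,\lfloor k_nq_nt\rfloor/k_nq_n)$ changes $\pi_n$ on sets of summable measure. So, without changing the limit or losing untwistedness, we may assume:

$$\text{all jumps lie in }Z_{k_nq_n},\quad k_n\text{ is tame},\quad k_n\ge q_n\log^2(1/\delta_n).\tag{4}$$

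**Lemma 10.** *Up to isomorphism, the tame twisted circular systems are the limits of free processes. Untwisted systems correspond to untwisted processes.*

⊢ Given the words, put $S_n=\mathcal W_n$ and identify $(u,j\alpha_n)$ with the cyclic shift $i\mapsto u(j+i)$. On $[\ell/k_nq_n,(\ell+1)/k_nq_n)$ set $\pi_n(w,t)=w_\ell$, and extend equivariantly. This is a free process.

For $a\in\Omega$, let $x^n$ be the periodic extension of the word $a_n$. Suppose that the second coordinate of $a_{n+1}$ is farther than $2\eta_n$ from $Z_{k_nq_n}$. Then $x^{n+1}$ and $x^n$ agree on $[-q_n,q_n]$. Almost surely this holds for all large $n$. Hence $x^n$ converges to a sequence $x$, which agrees with $x^n$ on that interval for large $n$.

By item 1 of Definition 5, $x$ determines $a$. The map $a\mapsto x$ intertwines $U$ with the shift, and its law is the required weak limit.

Conversely, take a free process satisfying (4). Starting at a large index, choose $|S_n|$ binary words with distinct cyclic shifts. Given $\mathcal W_n$, the map $\pi_n(s,\cdot)$ prescribes an $(n+1)$-word off its boundary.

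Since $\eta_nq_{n+1}\ge1$, the number $B$ of boundary positions is at least $k_nq_n\eta_nq_{n+1}$. Since $\eta_n\ge\delta_n/2$, condition (4) gives $\log(q_{n+1}|S_{n+1}|)=o(B)$.

Fill the boundaries one word at a time. Of the $2^B$ fillings, at most $q_{n+1}|S_{n+1}|$ give a shift of an earlier word. At most $q_{n+1}2^{B/2}$ give a word fixed by a non-trivial cyclic shift. So an admissible filling remains. The resulting words define the given process. ⊣

## 5 The Anosov-Katok method of conjugacy

### 5.1 Sorting rectangles by diffeomorphisms

In [FW], permutations of rectangles are approximated by long products of swaps. We need polynomial bounds, so we use three maps instead. The third is the triangular rearrangement of Knothe [Kn].

**Lemma 11.** *Cut the unit square by horizontal and vertical lines into rectangles $P_1,\dots,P_N$, numbered in any order. Cut $[0,1]$ into consecutive intervals $Y_i$ with $|Y_i|=\operatorname{area}(P_i)$. For $0<\epsilon<1/2$ there is an area preserving diffeomorphism $G$ of $\mathbb A$ such that:*

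1. *$G$ preserves $\{0\}\times[0,1]$ and is the identity within $(\epsilon/N)^C$ of the boundary.*
2. *$\|G^{\pm1}\|_{C^r}\le C_r(N/\epsilon)^{C_r}$ for every $r$.*
3. *Outside a set of measure $\epsilon$, if $z\in P_i$ then $G(z)\in\mathbb T\times Y_i$.*

⊢ Put $\eta=c\epsilon/N^2$. Discard the rectangles with a side shorter than $3\eta$. Remove an $\eta$-collar from each of the others to get $P_i'=J_i'\times I_i'$. The lost area is at most $CN\eta$. Choose pairwise disjoint intervals $J_i\subset J_i'$, with lengths and gaps at least $\eta/3N$.

On the $\eta/2$-neighborhood of $P_i'$ define

$$\Phi_1(x,y)=\big((1-\chi(y))x+\chi(y)\varphi(x),\ y\big).$$

Here $\chi$ is a bump function equal to 1 on $I_i'$. The increasing diffeomorphism $\varphi$ is the identity near the ends of the neighborhood and sends $J_i'$ into $J_i$. Elsewhere $\Phi_1$ is the identity.

Define $\Phi_2$ in the same way with the coordinates exchanged. Over $J_i$, it squeezes $[\eta,1-\eta]$ into the $i$th of $N$ disjoint consecutive intervals. The one-dimensional maps can be obtained by mollifying piecewise affine maps. Then all derivatives of $\Phi=\Phi_2\Phi_1$ and of $\Phi^{-1}$ have polynomial bounds in $N/\epsilon$. Moreover $\Phi(P_i')$ lies below $\Phi(P_j')$ whenever $i<j$.

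The density $\rho=\det D\Phi^{-1}$ equals 1 near the boundary of the square, so it is smooth on $\mathbb A$. The map

$$\Phi_3(x,y)=\left(\frac{\int_0^x\rho(u,y)\,du}{\int_0^1\rho(u,y)\,du},\ \int_0^y\!\!\int_0^1\rho(u,v)\,du\,dv\right)$$

is a diffeomorphism of $\mathbb A$ with Jacobian $\rho$. Thus $G=\Phi_3\Phi$ preserves area and satisfies 1 and 2.

The height of $G(z)$ is the area of the set of $z'$ with $\Phi(z')$ below $\Phi(z)$. For $z\in P'_i$, this height is within $CN\eta$ of $Y_i$. The points whose height is that close to an endpoint of some $Y_j$ have measure at most $CN^2\eta$. This gives 3. ⊣

### 5.2 Smooth realization

**Theorem 12.** *The limit of a free process is isomorphic to an Anosov-Katok diffeomorphism of the disc, and to one of the annulus, with $\beta_n=\alpha_n$. The conjugacies satisfy (3) and are the identity near the boundary. They are untwisted if the process is.*

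⊢ Assume (4). For each $n$, cut $[0,1]$ into intervals $I_s$, $s\in S_n$, of lengths $\nu_n(s)$. Put $c_n(x,y)=(s,\lfloor q_nx\rfloor/q_n)$ for $y\in I_s$.

The sector $[0,1/q_n)\times[0,1]$ is the union of tamely many rectangles

$$P=[\ell/k_nq_n,(\ell+1)/k_nq_n)\times I_s,\qquad s\in S_{n+1}.$$

On $P$, the map $\pi_n(s,x)$ has a constant value $(s(P),t(P))$. Number the rectangles so that their labels $s(P)$ follow the order of the intervals $I_{s(P)}$.

Rescale the sector to the unit square and apply Lemma 11 with $\epsilon=1/q_n$. The relation $\nu_n=\nu_{n+1}\Pi_n$ gives $Y_P\subset I_{s(P)}$. Also $|Y_P|\le1/k_n\le1/q_n$.

Copy $G$ to every sector and follow it by a shear $(x,y)\mapsto(x+g(y),y)$. We take $g=t(P)$ on $Y_P$, except in collars of total length $1/q_n$, where $g$ is cut off to zero. The result $h_{n+1}$ commutes with $R_{\alpha_n}$. Outside a set of measure $C/q_n$ it satisfies

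$$h_{n+1}(z)\in[t(P)+c,\ t(P)+c+1/q_n)\times Y_P\quad\text{for }z\in R_cP,\ c\in Z_{q_n}.\tag{5}$$

If the process is untwisted, then $g=0$.

Each $C^r$-norm of $h_{n+1}^{\pm1}$ is tame. This remains true on the disc, because $h_{n+1}$ is the identity on a collar whose width has tame reciprocal. Put $H_{n+1}=H_nh_{n+1}$. The chain rule gives

$$\log\|H_{n+1}^{\pm1}\|_{C^r}\le C_r\big(1+\log\|H_n^{\pm1}\|_{C^r}+\log\|h_{n+1}^{\pm1}\|_{C^r}\big).$$

As $\log(1/\delta_n)/\log(1/\delta_{n-1})\to\infty$, induction shows that $\|H_{n+1}^{\pm1}\|_{C^r}$ is tame. Hence (3) holds, and the limit $f$ is at a negligible uniform distance from $T_n$.

We apply Lemma 9 to $a_n=c_n\circ H_n^{-1}$, whose labels have distribution $\nu_n$. Condition 1 follows from (5).

For condition 2, note that $a_n\circ T_n=a_n+\alpha_n$. The maps $H_n^{-1}f$ and $H_n^{-1}T_n$ are negligibly close, and the boundaries of the atoms of $c_n$ have tame length. So $a_n\circ f=a_n+\alpha_n$ outside a negligible set.

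For condition 3, use (5) again. Outside sets of summable measure, $a_{n+1}(z)$ locates $H_n^{-1}z$ in a set of diameter $Cq_n^{-1/2}$. Since $\|DH_n\|\le q_n^{o(1)}$, it locates $z$ with an error tending to zero. ⊣

## 6 A symbolic representation of Anosov-Katok systems

### 6.1 A criterion for regularity

**Lemma 13.** *Let $f$ be an ergodic volume preserving homeomorphism of a compact connected Riemannian manifold of dimension at least two, and let $\alpha$ be irrational. Suppose that there is a non-decreasing $L(m)=m^{o(1)}$ such that:*

*(a) $\Delta(m)\le L(m)\|m\alpha\|^{1/3}$ for all $m\ge1$.*

*(b) For each $c>0$, $\Delta(m)\ge1/m$ for all large $m$ with $\|m\alpha\|\ge c$.*

*(c) For large $N$ and $1/N\le\epsilon\le1/2$, all but measure $\epsilon$ is covered by $(L(N)/\epsilon)^C$ sets $E$ with $\operatorname{diam}f^mE\le\epsilon$ for $0\le m\le N$.*

*Then $f$ is regular and faithful for some Liouville sequence for $\alpha$.*

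⊢ Let $Q_j$ be the continued fraction denominators of $\alpha$. Call $j$ *active* if $L(Q_{j+1})>Q_j^{1/6}$. For inactive $j$ and $0\le b\le Q_{j+1}/Q_j$, we have $\|bQ_j\alpha\|\le1/Q_j$. Hence $\Delta(bQ_j)\le Q_j^{-1/6}$.

Suppose that all $j\in[i,i')$ are inactive and $0\le m\le Q_{i'}$. Expand greedily $m=m'+\sum_{i\le j<i'}b_jQ_j$ with $0\le m'\le Q_i$. Since $\Delta$ is subadditive and $Q_{j+2}\ge2Q_j$,

$$\sup d(f^m,f^{m'})\le CQ_i^{-1/6},\qquad\Delta(m)\le L(Q_i)\big(\|m\alpha\|+C/Q_i\big)^{1/3}+CQ_i^{-1/6}.\tag{6}$$

If only finitely many indices were active, (6) would give $\Delta(m)\to0$ as $\|m\alpha\|\to0$. Then $m\alpha\mapsto f^m$ would extend to a continuous circle action. No orbit would be dense, contrary to ergodicity.

So the active convergents form an infinite sequence $p_n/q_n$. For the $n$th active index $j$, put $N_n=Q_{j+1}$. Then $q_n\le L(N_n)^6$ and $\delta_n\asymp1/(q_nN_n)$. The sequence is therefore Liouville, and $L(N_n)$ is tame. By (6),

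$$\Delta(m)\le L(N_n)\|m\alpha\|^{1/3}+\delta_n^{1/7}\qquad(|m|\le q_{n+1}).\tag{7}$$

This gives (R) for Lipschitz functions. Condition (C) for these functions follows from the first inequality in (6), together with (c) for $N=N_n$ and $\epsilon=q_n^{-\kappa-1}$.

Finally, suppose that a prime $p$ divides all large $q_n$ and that $f^{q_n/p}\to\mathrm{id}$ weakly. Choose a multiple $j_n<q_n$ of $q_n/p$ with $j_n\alpha_n\equiv1/p$. Then $f^{j_n}\to\mathrm{id}$ weakly.

By (7), $\Delta(j_{n+1}-j_n)\le2\delta_n^{1/7}$. So $f^{j_n}$ converges uniformly, necessarily to the identity, and $\Delta(j_n)\le C\delta_n^{1/7}<1/j_n$. This contradicts (b). ⊣

### 6.2 Maps of slow growth

We use Brouwer's lemma in the following form [Fr, Proposition 1.3]. If an orientation preserving homeomorphism of the plane has no fixed point, then an open disc disjoint from its image is disjoint from all its forward images. The idea of deriving a displacement bound from it is due to Avila, Fayad, Le Calvez, Xu and Zhang [AFLXZ].

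**Lemma 14.** *Let $f$ be an area preserving bi-Lipschitz homeomorphism of the disc, annulus or torus, isotopic to the identity, with irrational rotation number $\alpha$. If $\operatorname{Lip}(f^m)=|m|^{o(1)}$, then (a), (b) and (c) hold.*

⊢ Condition (c) is immediate, and (b) follows from (2). Put $L_0(N)=\max_{|m|\le N}\operatorname{Lip}(f^m)$.

On the disc, Brouwer's lemma and preservation of area give an interior fixed point. Move it to $0$ by a smooth area preserving conjugacy and remove it. In all cases we work on the universal cover of the interior, which is a plane.

Let $g=f^m$, and choose $\beta\equiv m\alpha$ with $|\beta|=\|m\alpha\|$. Let $\tilde g$ be the lift with rotation number $\beta$. We compare the displacement of $\tilde g^k$ with $k\beta$.

On the annulus and torus, the displacement is periodic and $CL_0(mk)$-Lipschitz. It is therefore within $CL_0(mk)$ of its mean.

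On the disc, join $z$ radially to the boundary. The image of this segment under $g^k$ has length at most $L_0(mk)$ and stays at distance at least $|z|/L_0(mk)$ from $0$. So the angular displacement of $z$ is within $1+L_0(mk)^2/|z|$ of $k\beta$.

In every case the error is $o(k)$, so $\tilde g$ has no fixed point.

Let $B$ be a small round disc in the interior with $gB\cap B=\emptyset$, whose closure avoids the removed point. An orbit of $\tilde g$ meets each lift of $B$ at most once. Hence an orbit segment of length $k$ visits $B$ at most $k|\beta|+o(k)$ times on the disc or annulus. On the torus it does so at most $CL_0(mk)(k|\beta|+L_0(mk))$ times.

The mean number of visits is $k\operatorname{area}(B)$. Let $k\to\infty$ in the first two cases, and take $k=\lceil1/|\beta|\rceil$ in the third. We get

$$\operatorname{area}(B)\le CL_0(2m/|\beta|)^2|\beta|.$$

The ball of radius $\Delta(m)/(1+L_0(m))$ about a point of maximal displacement is disjoint from its image. It contains such a $B$ of comparable radius. Thus

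$$\Delta(m)\le CL_0(2m/|\beta|)^2|\beta|^{1/2}\le C_\epsilon m^\epsilon|\beta|^{1/3}$$

for every $\epsilon>0$. This is (a). ⊣

### 6.3 Arbitrary conjugacies

Condition (1) gives no direct bound on $H_n$. The next lemma compensates for this. Its middle step is an elementary quantitative Sard estimate, in the spirit of Yomdin.

**Lemma 15.** *Let $\phi^t=HR_tH^{-1}$ act on the disc or annulus, with $H$ area preserving. Let $\xi$ be its generator and put $\Lambda=2+\|\xi\|_{C^2}$.*

1. *$\Lambda^r\le C_r\|\xi\|_{C^{3r}}$ for every $r\ge1$.*
2. *For $0<\epsilon\le1/2$, all but measure $\epsilon$ is covered by $(\Lambda/\epsilon)^C$ sets $E$ with $\operatorname{diam}\phi^tE\le\epsilon$ for all $t$.*

⊢ The field $\xi$ is Hamiltonian, with Hamiltonian $\Psi=y\circ H^{-1}$, and $\Psi$ is uniformly distributed on $[0,1]$. In particular $\|\xi\|_\infty\ge c$. The interpolation inequality $\|\Psi\|_{C^3}^r\le C_r\|\Psi\|_\infty^{r-1}\|\Psi\|_{C^{3r}}$ gives 1.

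On a ball of radius $r\le1$, the oscillation of $\Psi$ is at least the area, hence at least $cr^2$. Taylor's formula gives

$$|\xi(z)|/r+|D\xi(z)|+r\Lambda\ge c.$$

Taking $r$ to be a small multiple of $1/\Lambda$, we find that $|D\xi(z)|\ge c$ wherever $|\xi(z)|\le c/\Lambda$.

Cut the surface by a grid of mesh $c/\Lambda$, and let $\eta\le c/\Lambda$. On each piece meeting $\{|\xi|\le\eta\}$, some fixed partial derivative $\partial_i\xi_j$ stays at least $c$ in modulus. Integrating along lines in direction $i$ gives

$$\operatorname{area}\{|\xi|\le\eta\}\le C\eta\Lambda.$$

An orbit meeting this set spends time at least $c/\Lambda$ in $\{|\xi|\le3\eta\}$. The union of these orbits therefore has area at most $C\eta\Lambda^2$. Take $\eta=c\epsilon/\Lambda^2$.

On an orbit with $|\xi|\ge\eta/2$, put $\zeta=\nabla\Psi/|\nabla\Psi|^2$. Since $\xi\Psi=0$ and $\zeta\Psi=1$, we have $[\xi,\zeta]=\gamma\xi$, with $|\gamma|\le(\Lambda/\eta)^C$. In the frame $(\xi,\zeta)$, the derivative $D\phi^t$ is a shear whose coefficient is an integral of $\pm\gamma$. Thus $\|D\phi^t\|\le(\Lambda/\eta)^C$ on such orbits.

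Now take a segment of length $(\eta/\Lambda)^{C'}$, with $C'$ large, starting on an orbit with $|\xi|>\eta$. As long as the orbits through the segment satisfy $|\xi|\ge\eta/2$, its images have length at most $c\eta/\Lambda$. This forces $|\xi|\ge3\eta/4$ on them. By continuity the bound holds along the whole segment. A grid of this mesh proves 2. ⊣

**Lemma 16.** *An Anosov-Katok diffeomorphism $f$ of the disc or annulus with irrational rotation number satisfies (a), (b) and (c). The same holds on any manifold under (3), and in that case $\|Df^m\|=|m|^{o(1)}$.*

⊢ In the first case put $\Lambda_n=2+\|\xi_n\|_{C^2}$. In the second put $\Lambda_n=2+C\|H_n^{\pm1}\|_{C^2}^3$. By Lemma 15 or by (3),

$$\sum_i|\beta_{i+1}-\beta_i|\Lambda_{i+1}^r<\infty\quad\text{for every }r.$$

Fix $0<\theta<1/2$. For every large $t$ there is an $n$ with

$$\Lambda_n\le t^\theta,\qquad\sum_{i\ge n}|\beta_{i+1}-\beta_i|\Lambda_{i+1}\le t^{-3}.$$

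Indeed, if infinitely many indices satisfy the first inequality, take a large one. Otherwise take the last one and use $r=1+4/\theta$.

Since $T_{i+1}^m=\phi_{i+1}^{m(\beta_{i+1}-\beta_i)}T_i^m$, it follows that

$$\sup d(f^m,T_n^m)\le|m|t^{-3},\qquad|\alpha-\beta_n|\le t^{-3}.\tag{8}$$

Also, $T_n^m$ moves points by at most $\Lambda_n\|m\beta_n\|$. Taking $t=m/\|m\alpha\|$ gives $\Delta(m)\le C_\theta m^\theta\|m\alpha\|^{1-\theta}$, and hence (a).

In the first case, (b) follows from (2). Condition (c) follows from Lemma 15 and (8) with $t=N$.

In the second case, the first estimate in (8) also holds in $C^1$. With $t=|m|$ it gives $\|Df^m\|\le C|m|^\theta$, and hence (c). If $\|m\alpha\|\ge c$, effectiveness of the action gives $\Delta(m)\ge c'/\Lambda_n-m^{-2}$, which proves (b). ⊣

### 6.4 Building the towers

**Proposition 17.** *A regular transformation is isomorphic to the limit of a circular process.*

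⊢ **One observable.** Choose regular functions $f_1,f_2,\dots$ that separate the points of a set of full measure. Put $F=(f_i):X\to Y=\mathbb C^{\mathbb N}$.

Let $r_n\to\infty$ so slowly that $f_1,\dots,f_{r_n}$ satisfy (R) and (C) at stage $n$ with $\kappa=21$, and the product $K_n$ of their bounds is tame. Give $Y$ the metric

$$d(y,y')=\sum_i\omega_i\min(1,|y_i-y_i'|),$$

where $\omega_i>0$, $\sum\omega_i\le1$ and $\sum_{i>r_n}\omega_i\le q_n^{-21}$. Then $F$ satisfies (R) and (C) in this metric, with $\kappa=20$.

**The levels.** Give $Y^{Z_{q_n}}$ the averaged metric $\bar d$ and the action $(gW)(t)=W(t+g)$. Define the name $W_n(x)$ by

$$W_n(x)(j\alpha_n)=F(T^jx),\qquad0\le j<q_n.$$

Put $\rho_n=q_{n-1}^{-10}$. By (C) there are at most $K_{n-1}$ centers $V_i$ such that, outside measure $\rho_n$, the name $W_n(x)$ is at distance less than $\rho_n$ from a center.

We use the familiar device of a random radius. Since $K_{n-1}/\rho_n\le q_n$, averaging gives an $r\in[\rho_n,2\rho_n]$ with

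$$\mu\big\{x:|\bar d(W_n(x),gV_i)-r|\le q_n^{-5}\text{ for some }g,i\big\}\le2q_n^{-3}.\tag{9}$$

Fix a representative containing $0$ in each translation class of non-empty subsets of $Z_{q_n}$. Given $W$, let $i$ be the first index for which

$$B=\{g:\bar d(W,gV_i)<r\}$$

is non-empty. Let $\Gamma$ be the stabilizer of $B$, and write $B=B_0+g$ with $B_0$ the chosen representative. Put

$$\Theta_n(W)=((i,\Gamma),\ g+\Gamma).$$

If there is no such $i$, send $W$ to one extra fixed point. This defines a set $A_n$ and an equivariant map $\Theta_n$ into it. Note that $g+\Gamma\subset B$.

Put $a_n=\Theta_n\circ W_n$. By (9) and Markov's inequality, every measurable $W'$ satisfies

$$\int\bar d(W',W_n)\,d\mu\le q_n^{-8}\quad\Longrightarrow\quad\mu\{\Theta_nW'\ne a_n\}\le3q_n^{-3}.\tag{10}$$

Condition (R) with $m=q_n$ lets us apply (10) to $W'=(-\alpha_n)(W_n\circ T)$. Thus

$$\mu\{a_n\circ T\ne a_n+\alpha_n\}\le3q_n^{-3}.$$

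This is condition 2 of Lemma 9. It also shows that, for $|j|\le q_n$, we have $a_n\circ T^j=a_n+j\alpha_n$ outside measure $3q_n^{-2}$. Hence the law of $a_n$ is within $Cq_n^{-2}$ of an invariant measure. We use these two facts at level $n+1$.

**Approximating $F$ by step functions.** Write $\rho=\rho_{n+1}=q_n^{-10}$. The name $W_{n+1}$ is at mean distance at most $3\rho$ from a function of $a_{n+1}$. Hence the same is true of $F\circ T^j$ for some $j<q_{n+1}$. Shifting by $j$, we get $V:A_{n+1}\to Y$ with

$$\int d(F,V\circ a_{n+1})\,d\mu\le4\rho.$$

If $g=m\alpha_{n+1}$ with $0\le m<q_{n+1}$ and $\|g\|\le1/2K_n$, then (R) applies to $m$. For all such $g$ we therefore have

$$\int d\big(V(a_{n+1}+g),V(a_{n+1})\big)\,d\mu\le C\rho.\tag{11}$$

Divide each circle $\mathbb T/\Gamma_s$ into $\lceil2K_n/|\Gamma_s|\rceil$ equal arcs. An arc has length at most $1/2K_n$. It is either the whole circle or has length at least $1/4K_n$. Consequently, for $a\in A_{n+1}$, the uniform distribution on the points of its arc is at most $C$ times the distribution of $a+g$, with $g$ uniform among the shifts in (11).

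On each arc, choose a value of $V$ that minimizes the mean distance to the other values on that arc. This gives $\Gamma_s$-periodic step functions $\tilde V(s,\cdot)$ on $\mathbb T$, with at most $4K_n$ jumps, such that

$$\int d(F,\tilde V\circ a_{n+1})\,d\mu\le C\rho.\tag{12}$$

These errors are summable, so condition 3 of Lemma 9 holds.

**The connecting maps.** Define

$$\pi_n(s,t)=\Theta_n\big(g\mapsto\tilde V(s,t+g)\big),\qquad g\in Z_{q_n}.$$

This is equivariant and $\Gamma_s$-periodic, and it has at most $4K_nq_n$ jumps.

For $0\le j<q_n$, the points $j\alpha_{n+1}$ and $j\alpha_n$ are negligibly close. Hence $\tilde V(a_{n+1}\circ T^j)=\tilde V(a_{n+1}+j\alpha_n)$ outside a negligible set. By (12), the name $g\mapsto\tilde V(a_{n+1}+g)$ is at mean distance at most $C\rho\le q_n^{-8}$ from $W_n$. Now (10) gives condition 1 of Lemma 9.

It remains to count labels. At most $2K_n^2$ labels at level $n+1$ have $|\Gamma_s|<2K_n$. For the others, $\pi_n(s,\cdot)$ is constant. Merge those with the same constant value into a single label with group $Z_{q_{n+1}}$. This leaves at most $2K_n^2+|A_n|\le2K_n^2+q_n^3$ labels.

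Conditions 1 and 2 pass to the merged maps. So does 3, because the merged $a_{n+1}$ still determines the original $\pi_n(a_{n+1})$. Lemma 9 finishes the proof. ⊣

### 6.5 Making the process free

**Lemma 18.** *If the limit of a circular process is ergodic, non-atomic and faithful, then it is isomorphic to the limit of a free process.*

⊢ Write $Z=Z_{q_n}$ and choose a section $\sigma:A_n\to S_n\times Z$ of the quotient map. Fix $s\in S_{n+1}$. Put $\Gamma=\Gamma_s$ if $\pi_n(s,\cdot)$ is non-constant, and $\Gamma=\{0\}$ otherwise. In either case $|\Gamma|\le K_n$.

In each primary component of $\Gamma$, choose representatives modulo $\Gamma\cap Z$. Let $\mathcal R$ be the set of their sums. Every $t\in\mathbb T$ is uniquely of the form $t_0+r+c$, with $0\le t_0<1/|\Gamma+Z|$, $r\in\mathcal R$ and $c\in Z$. Set

$$\tilde\pi_n(s,t)=\sigma(\pi_n(s,t_0))+c.$$

This lifts $\pi_n$, is equivariant, and has at most $K_n+K_nq_n$ jumps. We obtain a free process with the same weights. Its limit factors onto the given one.

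We claim that for $\gamma\in\Gamma$,

$$\tilde\pi_n(s,t+\gamma)=\tilde\pi_n(s,t)+\gamma'\quad\text{for some }\gamma'\in\langle\gamma\rangle.\tag{13}$$

Indeed, $\gamma'$ is defined by $r+\gamma=r'+\gamma'$, with $r'\in\mathcal R$ and $\gamma'\in\Gamma\cap Z$. Consider one primary component. If the component of $\gamma$ lies in $Z$, it equals that of $\gamma'$. Otherwise it generates a group containing that component of $\Gamma\cap Z$, because the subgroups of a cyclic $p$-group are nested. This proves (13).

Let $s_n$ be the label of $a_n$. If $\pi_n(s_{n+1},\cdot)$ is constant, then $a_n+\alpha_n=a_n$. Almost surely this happens only finitely often, since otherwise $Ua=a$.

Two lifts of a typical $a$ differ at level $n$ by some $\gamma_n\in\Gamma_{s_n}$. By (13), $\gamma_n\in\langle\gamma_{n+1}\rangle$ for all large $n$. If the lifts are distinct, some prime $p$ therefore satisfies $Z_p\subset\Gamma_{s_n}$ for all large $n$.

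For each $p$ this event is invariant. If it had full measure, then $p$ would divide all large $q_n$, and Lemma 8 would give $U^{q_n/p}\to\mathrm{id}$. So it is null, and the factor map is almost everywhere one-to-one. ⊣

**Lemma 19.** *The limit of a free process is isomorphic to the limit of an untwisted process over the same Liouville sequence if and only if it has the eigenvalue $e(\alpha)$.*

⊢ Write $a_n=(s_n,t_n)$. If the process is untwisted, then $\|t_{n+1}-t_n\|\le1/q_n$. The limit $\psi=\lim t_n$ satisfies $\psi\circ U=\psi+\alpha$.

Conversely, let such a $\psi$ be given. It is uniformly distributed. Put $N_n=q_nK_n$, and let $[t]_N$ denote $t$ rounded down to $Z_N$. Define

$$\theta_n=[\psi]_{q_n},\qquad a_n'=\big((s_n,[\theta_n-t_n]_{N_{n-1}}),\ \theta_n\big).$$

If $\pi_n(s,t-v)=(s^*,t^*)$, set

$$\pi_n'((s,v),t)=\big((s^*,[\,[t]_{q_n}-t^*]_{N_{n-1}}),\ [t]_{q_n}\big).$$

This is an untwisted circular process.

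The point $a'_{n+1}$ locates $t_{n+1}$ within $1/N_n$. Outside measure $C/q_n$, it therefore determines $a_n$ and satisfies $\pi'_n(a'_{n+1})=a'_n$. Also $a'_n\circ U=a'_n+\alpha_n$ outside a negligible set. Lemma 9 applies. ⊣

### 6.6 Proofs of Theorems 1 and 2

⊢ In Theorem 1, condition 1 implies 4 by Lemmas 16 and 13. Every version of condition 3 implies 4 by Lemmas 14 and 13. Condition 4 implies 2 by Proposition 17 and Lemmas 18 and 10.

Condition 2 implies 1 by Lemma 10 and Theorem 12. The diffeomorphism so obtained satisfies (3), so Lemma 16 gives condition 3. Its conjugacies are the identity near the boundary, so the annulus can be glued into a torus.

For Theorem 2, recall that the eigenvalue $e(\alpha)$ implies faithfulness. The "if" direction follows from Proposition 17 and Lemmas 18, 19 and 10. The "only if" direction follows from Theorem 1 and Lemmas 10 and 19. The last assertion is Theorem 12. ⊣

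Lemmas 16 and 13 also give a reduction of dimension.

**Corollary 20.** *An ergodic Anosov-Katok diffeomorphism of any compact connected manifold of dimension at least two, satisfying (3) and with $\lim\beta_n$ irrational, is isomorphic to an Anosov-Katok diffeomorphism of the disc with that rotation number.*

## 7 The spectrum

**Proof of Theorem 3.** ⊢ Let $\mathcal G_i$ be the part of $\mathcal G(b)$ given by $|m|\le i$ and $|c_n|\le b_n$ for all $n$. These compact sets exhaust $\mathcal G(b)$. It suffices to show that a unit vector $f\in L^2$ with spectral measure on $\mathcal G_i$ is regular.

For large $n$, every point of $\mathcal G_i$ is within $q_{n+1}^{-2}$ of some $u\alpha_{n+1}$, where

$$u=m+\sum_{j\le n}c_jq_j.$$

These integers are of tame size. Their number $D$ is at most $(2i+1)\prod_{j\le n}(2b_j+1)$. Spectral projections give an orthogonal decomposition $f=\sum_uf_u$ with

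$$\Big\|f\circ T^j-\sum_ue(ju\alpha_{n+1})f_u\Big\|_2\le2\pi/q_{n+1}\qquad(|j|\le q_{n+1}).$$

This implies (R).

The sequences $j\mapsto e(ju\alpha_{n+1})$ are orthonormal for the uniform measure on $0\le j<q_{n+1}$. The vector $(f_u(x))\in\mathbb C^D$ has mean square norm 1. Put $\epsilon=q_n^{-\kappa-1}$, and take an $\epsilon$-net, containing $0$, in the ball of radius $1/\epsilon$. It approximates this vector with mean error at most $2\epsilon$.

The net can be chosen with at most $(3/\epsilon^2)^{2D}$ points. This number is tame by hypothesis, which proves (C). The last assertion follows from Theorem 1. ⊣

A spectral condition of the same form is necessary.

**Proposition 21.** *The maximal spectral type of a tame twisted circular system is carried by $\mathcal G(b)$, with $b_n=2n^2k_n$. No root of unity other than $1$ is an eigenvalue.*

⊢ Let $|f|\le1$ depend on one coordinate of $\Omega$, and let $\sigma$ be its spectral measure. For large $n$, the function $f$ is a step function of $a_{n+1}$ with at most $k_nq_n$ jumps on each circle. By Lemma 8, for $0\le j\le q_{n+1}$,

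$$\int|e(j\omega)-1|^2\,d\sigma(\omega)\le Ck_nq_n\|j\alpha_{n+1}\|+q_{n+1}^{-10}.$$

Take $j=q_{n+1}$. Outside $\sigma$-measure $q_{n+1}^{-6}$, there is an integer $|u_n|\le q_{n+1}/2$ with $\|\omega-u_n\alpha_{n+1}\|\le q_{n+1}^{-3}$.

Next put $B=n^2k_nq_n$ and average over the $j<q_{n+1}$ with $\|j\alpha_{n+1}\|\le1/B$. The Dirichlet kernel estimate gives $\sigma\{|u_n|>B\}\le C/n^2$. So almost every $\omega$ has $|u_n|\le n^2k_nq_n$ for all large $n$.

Both $u_n\alpha_n$ and $u_{n-1}\alpha_n$ are then within $2q_n^{-3}$ of $\omega$. Hence $u_n-u_{n-1}=c_nq_n$ for an integer $|c_n|\le b_n$. Therefore $\omega=\lim u_n\alpha$ lies in $\mathcal G(b)$.

If $\omega$ is rational, these approximations force $u_n\alpha_n\equiv\omega\equiv u_n\alpha_{n+1}$ for large $n$. Since $u_n(\alpha_{n+1}-\alpha_n)$ is negligible, $u_n=0$ and $\omega=0$. ⊣

In particular, none of the maps in Theorem 1 has an odometer factor. For fast growing coefficients, the two spectral statements fit together.

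**Corollary 22.** *Let $\mathbb K$ be a uniform circular system of [FW], in a finite alphabet, with $l_n\ge2^{k_nq_n}$. Let $T$ be ergodic with the eigenvalue $e(\alpha)$. If the maximal spectral type of $T$ is absolutely continuous with respect to that of $\mathbb K$, then $T$ is isomorphic to an untwisted Anosov-Katok diffeomorphism.*

⊢ We have $\log(1/\delta_n)\ge ck_nq_n$ and $\prod_{j<n}(4j^2k_j+1)=q_n^{o(1)}$. Also $\log|\mathcal W_{n+1}|\le Ck_0\cdots k_n\le k_nq_n^{o(1)}$. Thus $\mathbb K$ is tame, and $b_n=2n^2k_n$ satisfies the hypothesis of Theorem 3. Apply Proposition 21 and Theorems 3 and 2. ⊣

## 8 Two Questions

The first concerns condition 3 of Theorem 1. For smooth ergodic pseudo-rotations of the disc, can subpolynomial growth be weakened to polynomial growth? Polynomial growth and a Liouville rotation number already imply rigidity [AFLXZ], and the mixing examples of [WYZ] grow faster than any polynomial.

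The second concerns condition (1). Suppose that the $h_{n+1}$ commute with $R_{\beta_n}$, but assume only that the $T_n$ converge in $C^\infty$. Can an ergodic limit lie outside the class described here?
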